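\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand\RR{\mathbb R}
\newcommand\ZZ{\mathbb Z}
\newcommand\wM{\widetilde M}
\newcommand\cX{\mathcal X}
\newcommand\cC{\mathcal C}
\newcommand\cU{\mathcal U}
\newcommand\Tw{\operatorname{Tw}}
\newcommand\GL{\operatorname{GL}}
\newcommand\SL{\operatorname{SL}}
\newcommand\Sp{\operatorname{Sp}}

\title{Orbit equivalences of Teichm\"uller flows are linear}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $M$ and $N$ be $\GL^+(2,\RR)$-orbit closures of translation surfaces, with $M$ of rank at least two. We show that a homeomorphism of unit area loci which sends oriented Teichm\"uller geodesics to oriented Teichm\"uller geodesics becomes time-preserving and linear in absolute periods after sliding along the geodesics. If $M$ is arithmetic or has rel at most one, for example if $M$ is a stratum, it becomes linear in all periods. Thus the topology of the geodesic foliation determines the lengths of closed geodesics and, up to reflection, the complex structure and the $\GL^+(2,\RR)$-action. As an application we characterize loci of covers among totally geodesic subvarieties of moduli space by a topological condition.
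\end{abstract}
\maketitle

\section{Introduction}

Let $(X,\omega)$ be a translation surface and $\Sigma$ its set of zeros and marked points. The class $[\omega]=x+iy\in H^1(X,\Sigma;\mathbb C)$ gives local coordinates on its stratum, in which the Teichm\"uller flow is
\[
g_t(x,y)=(e^tx,e^{-t}y).
\]
By \cite{EM,EMM,Fi1}, every $\GL^+(2,\RR)$-orbit closure is an immersed algebraic suborbifold, locally cut out by real linear equations. We call a connected manifold $M$ a \emph{linear manifold} if it finitely covers such an orbifold and the points of $\Sigma$ can be labeled over $M$. Strata of quadratic differentials are included by passing to holonomy double covers. The \emph{rank} of $M$ is half the number of independent absolute periods, and its \emph{rel} is $\dim M-2\operatorname{rank}M$. It is \emph{arithmetic} if the equations can be taken rational. We write $M_1$ for the unit area locus.

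Royden \cite{Ro} showed that isometries of Teichm\"uller spaces are geometric, and Benirschke and Serv\'an \cite{BS} proved the same for isometric embeddings. In this paper we ask how much rigidity is left if one forgets the metric and remembers only the unparametrized geodesics, and we ask this for arbitrary orbit closures.

An \emph{orbit equivalence} is a homeomorphism $F:M_1\to N_1$ such that
\[
F(g_tp)=g_{\sigma(p,t)}F(p),
\]
where $\sigma$ is continuous and each $\sigma(p,\cdot)$ is an increasing homeomorphism of $\RR$ fixing $0$. It is a \emph{conjugacy} if $\sigma(p,t)=t$. A \emph{linear isomorphism} is an area-preserving diffeomorphism $M\to N$ of the form $(x,y)\mapsto(Lx,Ly)$ in period coordinates, with $L$ linear. Such a map is biholomorphic and commutes with $\GL^+(2,\RR)$. Examples come from pulling back differentials along a branched covering. Finally, applying $\operatorname{diag}(1,-1)$ to all surfaces of $N$ gives a conjugacy onto another linear manifold, the \emph{mirror image} of $N$.

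\begin{theorem}[\textbf{Orbit equivalences are linear}]\label{thm:main}
Let $M,N$ be linear manifolds with $\operatorname{rank}M\geq2$, and let $F:M_1\to N_1$ be an orbit equivalence. After possibly replacing $N$ by its mirror image,
\[
F(p)=g_{u(p)}\Phi(p)
\]
for a continuous function $u:M_1\to\RR$ and a conjugacy $\Phi$ with the following properties.
\begin{enumerate}
\item On absolute periods, $\Phi$ is given by a real linear symplectic isomorphism.
\item If $M$ is arithmetic or has rel at most one, then $\Phi$ is the restriction of a linear isomorphism $M\to N$.
\end{enumerate}
\end{theorem}

Nothing is assumed about $N$, about the regularity of $F$, or about the behavior of $F$ at infinity. The hypothesis in (2) holds for all strata of abelian or quadratic differentials and for all loci of covers of strata.

The theorem is false for Teichm\"uller curves. Finite area hyperbolic surfaces of the same type have orbit equivalent geodesic flows, and the modular curve has homeomorphic finite covers that are not isometric. If time is preserved, no assumption on the rank is needed.

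\begin{theorem}[\textbf{Conjugacies are linear}]\label{thm:conj}
If $F$ is a conjugacy, the conclusions of Theorem \ref{thm:main} hold in every rank, with $u$ constant.
\end{theorem}

We leave two cases open: orbit equivalences in rank one with positive rel, and the linearity of $\Phi$ on relative periods when $M$ is nonarithmetic with rel at least two.

\subsection{Consequences for Teichm\"uller dynamics}
Theorem \ref{thm:main} turns metric and flat data into topological invariants of the geodesic foliation.

\begin{corollary}\label{cor:dyn}
In the setting of Theorem \ref{thm:main}, $M$ and $N$ have the same rank and rel, and $F$ preserves the length of every closed orbit. In case (2), $F$ sends $\SL(2,\RR)$-orbits to $\SL(2,\RR)$-orbits, and the surfaces $p$ and $\Phi(p)$ have the same set of saddle connection directions for every $p\in M_1$.
\end{corollary}

\begin{proof}
Only the last claim needs an argument. By Minsky and Weiss \cite{MW1}, there is a compact set $K\subset M_1$ meeting the horocycle orbit of every surface without horizontal saddle connections. If $p$ is such a surface, the horocycle orbit of $g_{-t}\Phi(p)$ meets $\Phi(K)$ for every $t$. A horizontal saddle connection on $\Phi(p)$ would give arbitrarily short saddle connections on the compact set $\Phi(K)$, so there is none. Now rotate, and exchange $M$ and $N$.
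\end{proof}

\subsection{Recognizing covering constructions}
Let $Z\subseteq\mathcal M_{g',n'}$ be a totally geodesic subvariety, and let $QZ$ be the bundle of quadratic differentials generating geodesics in $Z$. The open stratum of $QZ$ defines an orbit closure \cite{Wr2}. We call the Teichm\"uller flow on any linear manifold covering it a \emph{generic geodesic flow} of $Z$. In \cite[Cor.~1.3]{BS}, totally geodesic submanifolds that are isometric to a Teichm\"uller space are shown to be covering constructions. A topological hypothesis already produces the covers.

\begin{corollary}\label{cor:cover}
Let $2g+n\geq5$. Suppose a generic geodesic flow of $Z$ is orbit equivalent to one of $\mathcal M_{g,n}$. Then every $Y$ in a dense open subset of $Z$ admits a branched covering $\pi:Y\to X$ with $X\in\mathcal M_{g,n}$ and $Q_YZ=\pi^*Q(X)$.
\end{corollary}

The proof is at the end of the paper.

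\subsection*{Related work}
The closest results we know of assume that the Teichm\"uller metric is preserved. Besides \cite{Ro,BS}, these include the work of Markovic \cite{Ma}, Antonakoudis \cite{An}, and Gekhtman and Greenfield \cite{GG}. Totally geodesic subvarieties were recently classified by Apisa and Jia \cite{AJ}; we do not use their result. Arana-Herrera and Wright \cite{AHW} studied continuous symmetries of the earthquake flow. The graph of a linear isomorphism is of the type studied by Apisa and Wright \cite{AW} under the name quasi-diagonal.

For an entire moduli space, topological rigidity can be approached through Ivanov's theorem on commensurations of mapping class groups \cite{Iv}. We know of no such theorem for general orbit closures, but we borrow from it the idea of recognizing Dehn twists. The use of higher rank abelian groups, and the rescaling at a point of differentiability in Section \ref{sec:rel}, follow the pattern of Mostow rigidity \cite{Mo}. Lemma \ref{lem:hopf} is a form of Hopf's argument. Proposition \ref{prop:absconj} is modeled on the fact that conjugacies of negatively curved geodesic flows preserve the cross ratio \cite{Ot,Ha}.

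\subsection{Outline of the proof of Theorem \ref{thm:main}}
Write $(x',y')$ for the periods of $F(p)$. In Section \ref{sec:product} we show that the ray of $y'$ locally depends only on the ray of $y$. A cylinder twist fixes a piece of a hyperplane of rays, and this forces its image under $F_*$ to act as a transvection. Iterating twists in two independent classes of cylinders then yields a bilinear equation in $y$ and $y'$ on an open set (Section \ref{sec:twist}). Ergodicity spreads this equation over $M$, and the monodromy turns it into a linear relation between absolute periods (Section \ref{sec:abs}). For relative periods we use twists again, now to get a Lipschitz bound, and then the fact that $F$ must match collisions of zeros (Section \ref{sec:rel}).

\section{Preliminaries}

\subsection*{Periods and monodromy}
Let $\wM$ be the universal cover of $M$ and $\Gamma$ its deck group. The periods define a $\Gamma$-equivariant local diffeomorphism
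\[
(x,y):\wM\to T\times T,\qquad T\subseteq H^1(X,\Sigma;\RR).
\]
Put $d=\dim T$. Let $v\mapsto\bar v$ be the projection to absolute cohomology, $H$ the image of $T$, and $R\subset T$ the kernel. The group $\Gamma$ acts trivially on $R$, because $\Sigma$ is labeled. The area of a surface is the intersection pairing $\langle x,y\rangle$. This pairing is symplectic on $H$ \cite{AEM}, and the image of $\Gamma$ in $\Sp(H)$ is Zariski dense \cite{Fi3}. The corresponding objects for $N$ carry a prime.

Let $A$ be the group of maps $(x,y)\mapsto(sx,ty)$ with $s,t>0$. Let $J$ be rotation by $\pi/2$, lifted to $\wM$ through the rotations by smaller angles. It acts on periods by $(x,y)\mapsto(-y,x)$. A \emph{box} is an open subset of $\wM$ mapped homeomorphically by the periods onto a product of two convex sets. Its \emph{plaques} are the subsets on which $x$, or $y$, is constant.

\subsection*{Hyperbolicity}
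We use the norm $\|v\|_p=\sup_\gamma|v(\gamma)|/|\omega(\gamma)|$ of \cite{AGY}, where $\gamma$ runs over the saddle connections of $p$. It is continuous and $\Gamma$-equivariant, and
\begin{equation}\label{eq:agy}
\|v\|_p\leq e^{|t|}\|v\|_{g_tp}.
\end{equation}
The flow $g_t$ is ergodic for a probability measure of Lebesgue class on $M_1$ \cite{EM,EMM}. Forni \cite{Fo} proved that the top exponent $1$ of the Kontsevich--Zorich cocycle is simple, and the exponents on $R$ vanish. Hence, for almost every $p\in\wM_1$, we have $e^{-t}\|v\|_{g_{-t}p}\to0$ as $t\to\infty$ whenever $\langle v,y(p)\rangle=0$. Call $p$ \emph{generic} if this holds, its backward orbit is dense in $M_1$, and the same is true of $Jp$. We extend the notion to $\wM$ by scaling.

\begin{lemma}\label{lem:prox}
Let $p\in\wM_1$ be generic and let $p_1\in\wM_1$ be joined to $p$ by a straight segment on which $y$ is constant. For every $q\in\wM_1$ there are $t_k\to\infty$ and $\gamma_k\in\Gamma$ such that $\gamma_kg_{-t_k}p$ and $\gamma_kg_{-t_k}p_1$ both converge to $q$.
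\end{lemma}

\begin{proof}
Choose $\gamma_kg_{-t_k}p\to q$. The vector $v=x(p_1)-x(p)$ satisfies $\langle v,y(p)\rangle=0$, so $e^{-t_k}\gamma_kv\to0$. By uniqueness of path lifting, the translated segments eventually lie in any given box around $q$.
\end{proof}

Two points of a plaque with constant $y$ can be put in this position by rescaling their $x$-coordinates. Applying $J$ gives the same statement for the other plaques.

\begin{lemma}\label{lem:hopf}
A nonempty open set $O\subseteq\wM$ which is invariant under $\Gamma$ and $A$ is dense and connected.
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem:prox} with $q$ in a small ball inside $O$. It shows that, in any box, both plaques through a generic point lie in a single component of $O$. Given two generic points of the box, a plaque through the first meets a plaque through the second. Generic points are dense, so $O$ is dense and each box meets only one of its components. Since $\wM$ is connected, so is $O$.
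\end{proof}

\subsection*{Cylinder deformations}
Consider a horizontally periodic point of $\wM$, with core curves $\alpha_i$. We regard $\alpha_i$ as a functional on $T$. Let $\alpha_i^*$ be the relative cohomology class that counts upward crossings of $\alpha_i$. Put
\[
\Tw=T\cap\operatorname{span}(\alpha_i^*).
\]
This is the space of vectors in $T$ vanishing on all horizontal saddle connections. Let $\Tw^+\subset\Tw$ be the cone where all coefficients are positive, and let $\cX\subset T$ be the cone of vectors that are positive on all horizontal saddle connections. Varying lengths, twists and heights embeds $\cX\times\Tw^+$ in $\wM$. We call the image a \emph{chamber} and name its points by their periods $(x,h)$.

Divide the cylinders into classes $\cC_1,\dots,\cC_k$ according to proportionality of the functionals $\alpha_i$, and let $c_j$ be one of the functionals of $\cC_j$. We use the following results of Wright \cite[Thm.~1.10 and \S\S3, 4, 8]{Wr1} and Mirzakhani and Wright \cite[\S\S4, 5]{MiW}.
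\begin{itemize}
\item[(C1)] We have $\Tw=\bigoplus\Tw_j$, where $\Tw_j$ consists of the vectors
\[
w_n=\sum_{i\in\cC_j}n_i\,\frac{\alpha_i}{c_j}\,\alpha_i^*
\]
with $n$ in a rational subspace $V_j\subseteq\RR^{\cC_j}$.
\item[(C2)] Some chamber has $k\geq\operatorname{rank}M$, and some chamber has $R\subseteq\Tw$.
\item[(C3)] Over all chambers of $M$, only finitely many ratios $\alpha_i/c_j$ with $i\in\cC_j$, and only finitely many subspaces $V_j$, occur.
\end{itemize}

Integer vectors $n\in V_j$ give Dehn multitwists. Those which close up to loops in $M$ form a lattice $\Lambda_j$, whose index among the integer vectors is bounded in terms of $M$. We obtain a homomorphism $n\mapsto\tau_n$ from $\bigoplus\Lambda_j$ to $\Gamma$. Its image preserves the chamber, and
\[
\tau_nv=v+c_j(v)w_n\qquad(n\in\Lambda_j,\ v\in T).
\]

We need two further facts.
\begin{itemize}
\item[(C4)] Every horocycle orbit closure contains a horizontally periodic surface \cite{SW}.
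\item[(C5)] For $r\in R$, the path $s\mapsto(x+sr,y)$ starting at a given surface is defined for all real $s$ if and only if $r$ vanishes on every horizontal saddle connection \cite{MW2,BSW}.
\end{itemize}

\section{The product structure of an orbit equivalence}\label{sec:product}

From now on $F$ is an orbit equivalence. We extend it to $M$ so that it commutes with positive scalars, and lift it to universal covers. It is then equivariant for an isomorphism $\rho:\Gamma\to\Gamma'$, it sends $A$-orbits to $A$-orbits, and $\dim T'=d$. We write $(x'(p),y'(p))$ for the periods of $F(p)$, and $[v]$ for the ray through a nonzero vector $v$.

The map $J^{-1}FJ$ is again an orbit equivalence with the same $\rho$, and it is a conjugacy if $F$ is. Consequently every statement we prove about $y$ has a counterpart for $x$.

\begin{proposition}\label{prop:product}
On each box, $[y']$ is a function of $[y]$, and this function is a local homeomorphism between spheres of rays. If $F$ is a conjugacy, then on each box $y'=b(y)$ and $x'=a(x)$ for local homeomorphisms $a$ and $b$.
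\end{proposition}

\begin{proof}
Take $p,p_1,t_k,\gamma_k$ as in Lemma \ref{lem:prox}, and write
\[
F(g_{-t_k}p)=g_{-s_k}F(p),\qquad F(g_{-t_k}p_1)=g_{-s_k'}F(p_1),
\]
with $s_k,s_k'>0$. After translation by $\rho(\gamma_k)$, these two sequences have the same limit. By \eqref{eq:agy},
\[
\big\|y'(p)-e^{s_k'-s_k}y'(p_1)\big\|_{F(p)}
\leq\big\|e^{s_k}y'(p)-e^{s_k'}y'(p_1)\big\|_{g_{-s_k}F(p)}\longrightarrow0 .
\]
Thus $[y'(p)]=[y'(p_1)]$. For a conjugacy $s_k=s_k'$, so $y'(p)=y'(p_1)$. By continuity the same holds on every plaque with constant $y$. Moreover $[y']$ is $A$-invariant. This gives the asserted functions, and the same argument for $F^{-1}$ gives their local inverses.
\end{proof}

\section{The image of a cylinder twist}\label{sec:twist}

In this section $d\geq3$, and we fix a chamber $\cX\times\Tw^+$.

\begin{lemma}\label{lem:trans}
For each $j$ there are a functional $c_j'$ on $T'$ vanishing on $R'$ and a linear map $L_j:\Tw_j\to T'$ such that, for all $n=(n_1,\dots,n_k)\in\bigoplus\Lambda_j$,
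\[
\rho(\tau_n)v=v+\sum_jc_j'(v)L_j(w_{n_j}).
\]
\end{lemma}

\begin{proof}
First let $n\in\Lambda_j$, and fix a point $(x,h)$ of the chamber. The segment from $(x,h)$ to $\tau_n(x,h)$ is compact, so it persists when $h$ is replaced by a nearby $y\in T$. If $c_j(y)=0$, then $\tau_ny=y$, and the new segment joins a point to its image under $\tau_n$. By Proposition \ref{prop:product}, $[y']$ is constant along this segment, so this ray is fixed by $\rho(\tau_n)$.

As $y$ varies in $\ker c_j$ near $h$, we get a topological $(d-2)$-disc of fixed rays. It is connected, so it lies in one eigenspace. This eigenspace has dimension at least $d-1$ and its eigenvalue $\mu$ is positive. Now $\rho(\tau_n)$ is trivial on $R'$ and symplectic on $H'$. It therefore has determinant one, and $\mu^{-1}$ has the same multiplicity as $\mu$. Since $2(d-1)>d$, we get $\mu=1$. Hence
\[
\rho(\tau_n)v=v+c'(v)w',\qquad c'(w')=0,\quad c'|_{R'}=0.
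\]
The germ of the disc does not depend on $n\in\Lambda_j$, and it lies in at most one hyperplane. So one functional $c_j'$ works for all $n\in\Lambda_j$. Then $w'$ is additive in $n$, which defines $L_j$.

It remains to exclude cross terms. The operators $E_j=w_j'\otimes c_j'$ and $E_l=w_l'\otimes c_l'$ coming from two classes commute. If $E_jE_l\neq0$, comparing the images of $E_jE_l$ and $E_lE_j$ shows that $w_j'$ and $w_l'$ are proportional. But then $c_j'(w_l')=0$, so $E_jE_l=0$ after all.
\end{proof}

For $x\in\cX$, the point $J(x,h)$ has imaginary part $x$. By Proposition \ref{prop:product}, the ray $[y'(J(x,h))]$ does not depend on $h$. Let $\beta(x)$ be a vector on this ray. Then $[\beta(\tau_nx)]=[\rho(\tau_n)\beta(x)]$.

\begin{proposition}[Linearity on chambers]\label{prop:chamber}
One can rescale the pairs $(c_j',L_j)$ so that $L=\bigoplus L_j:\Tw\to T'$ is injective and
\begin{enumerate}
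\item $[y'(x,h)]=[Lh]$ for all $(x,h)\in\cX\times\Tw^+$;
\item for each $x\in\cX$ there is $\kappa(x)>0$ with $c_j'(\beta(x))=\kappa(x)c_j(x)$ for all $j$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Proposition \ref{prop:product}, the ray $B(h)=[y'(x,h)]$ is independent of $x$ and is a locally injective function of $[h]$. Fix $x$, and let $L_x:\Tw\to T'$ be the linear map that equals
\[
\frac{c_j'(\beta(x))}{c_j(x)}\,L_j\quad\text{on }\Tw_j .
\]
Let $n\in\bigoplus\Lambda_j$ have positive entries, and put $h=\sum c_j(x)w_{n_j}$. The rays of such $h$ are dense in $\Tw^+$. For $m\geq1$ we have $\tau_n^mx=x+mh$, so Lemma \ref{lem:trans} gives
\begin{equation}\label{eq:limit}
[\beta(x+mh)]=[\beta(x)+mL_xh].
\end{equation}

We compute the left side in another way, inside the $\GL^+(2,\RR)$-orbit of $(x,h)$. Start at $J(x+mh,h)$, which has periods $(-h,x+mh)$. Move the real part linearly from $-h$ to $x$; the area stays positive. Then divide the imaginary part by $m$. Neither step changes $[y']$, and we arrive at a point with periods $(x,h+x/m)$. Along the whole path from $(x,h)$, consisting of the twist, the rotation and these two steps, the imaginary part stays in the convex cone spanned by $x$ and $h$. The path therefore does not wind in $\GL^+(2,\RR)$, and its endpoint converges to $(x,h)$ in $\wM$ as $m\to\infty$.

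It follows that the rays in \eqref{eq:limit} converge to $B(h)$. By Proposition \ref{prop:product} they differ from $B(h)$ for large $m$. Hence $L_xh\neq0$ and $B(h)=[L_xh]$.

By continuity, $B(h)=[L_xh]$ for all $h\in\Tw^+$ with $L_xh\ne0$. Since $B$ is locally injective on rays, $L_x$ is injective. Two injective linear maps which agree on an open set of rays are positively proportional, so $L_x=\kappa(x)L_{x_0}$ for a fixed $x_0\in\cX$. Rescale the pairs $(c_j',L_j)$, keeping their products fixed, so that $L=L_{x_0}$. Both claims follow.
\end{proof}

\section{Linearity on absolute periods}\label{sec:abs}

\begin{proposition}\label{prop:abs}
Part (1) of Theorem \ref{thm:main} holds.
\end{proposition}

\begin{proof}
By (C2) there is a chamber with at least two classes. Consider the bilinear form
\[
\theta=c_2\otimes c_1'-c_1\otimes c_2'
\]
on $H\times H'$. It has rank at most two. It is nonzero because $c_1,c_2$ are independent and $c_1'\neq0$. By Propositions \ref{prop:chamber}(2) and \ref{prop:product}, we have $\theta(\bar y,\bar y')=0$ on a neighborhood of $J(x,h)$.

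For $p\in\wM$, let $\Theta(p)$ be the space of bilinear forms that vanish on $(\bar y,\bar y')$ near $p$. We have $\Theta(p)\subseteq\Theta(q)$ for $q$ near $p$. So the set where $\dim\Theta(p)$ is maximal is open, and $\Theta(p)$ is locally constant on it. This set is invariant under $\Gamma$ and $A$, hence dense and connected by Lemma \ref{lem:hopf}. By continuity and maximality, $\Theta(p)$ is then the same space $\Theta$ at all points of $\wM$. It is $\Gamma$-invariant and contains $\theta$.

Let $\mathfrak g$ be the Lie algebra of the Zariski closure of $\{(\gamma,\rho(\gamma))\}$ in $\Sp(H)\times\Sp(H')$. It surjects onto both simple factors. By Goursat's lemma, it is either their product or the graph of an isomorphism. In the first case it acts irreducibly on bilinear forms. Then $\Theta$ contains all of them, which is impossible because $\bar y$ and $\bar y'$ are nonzero. So $\mathfrak g$ is the graph of an isomorphism of symplectic Lie algebras. Such an isomorphism is conjugation by a linear map $P:H\to H'$ multiplying the symplectic form by $\pm1$, and $P$ is unique up to sign.

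Identify $H'$ with $H$ by $P$. Then $\Theta$ is a submodule of
\[
H^*\otimes H^*=\operatorname{Sym}^2H^*\oplus\textstyle\bigwedge^2_0H^*\oplus\RR\langle\cdot,\cdot\rangle ,
\]
a sum of three distinct irreducible $\mathfrak{sp}(H)$-modules. It does not contain the first summand, since the symmetric product of two nonzero vectors is nonzero. It is not equal to the third, since $\theta$ has rank less than $\dim H$. So it contains the second. This says that $\bar y\wedge\bar y'$ is a multiple of the invariant bivector. That bivector is not decomposable, so $\bar y\wedge\bar y'=0$.

The same reasoning applies to $x$, with the same $\mathfrak g$. Thus
\[
\bar x'=\kappa_1P\bar x,\qquad \bar y'=\kappa_2P\bar y
\]
for continuous nonvanishing functions $\kappa_1,\kappa_2$ on $\wM_1$. Choose the sign of $P$ so that $\kappa_1>0$. Equivariance shows that $\rho(\gamma)P$ is a positive multiple of $P\gamma$, and the symplectic forms force the multiple to be one. Hence $u=\log\kappa_1$ descends to $M_1$. Comparing areas gives $\kappa_1\kappa_2=\pm1$.

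Put $\Phi(p)=g_{-u(p)}F(p)$. Its absolute periods are $(P\bar x,\pm P\bar y)$. The points $\Phi(g_tp)$ and $g_t\Phi(p)$ lie on one orbit and have the same absolute periods, so they are equal. The flow acts freely on the universal covers, and $\Phi$ induces the same bijection of orbits as $F$. So $\Phi$ is a continuous bijection, and it is a conjugacy by invariance of domain. If the sign is negative, replace $N$ by its mirror image. This changes the sign of $y'$ and of the intersection form.
\end{proof}

\begin{proposition}\label{prop:absconj}
If $F$ is a conjugacy, part (1) of Theorem \ref{thm:main} holds in every rank, with $u$ constant.
\end{proposition}

\begin{proof}
On a box, preservation of area reads $\langle a(x),b(y)\rangle=\langle x,y\rangle$. Since $b$ is open, we can choose $y_1,y_2,\dots$ so that the classes $\overline{b(y_i)}$ form a basis of $H'$. The equations $\langle a(x),b(y_i)\rangle=\langle x,y_i\rangle$ then show that $\bar x'=P_1\bar x$ with $P_1$ linear. Likewise $\bar y'=P_2\bar y$.

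These maps agree on overlapping boxes, so they are globally defined and intertwine the monodromies. Considering $F^{-1}$ shows that they are invertible. By Zariski density, $P_2^{-1}P_1$ is a scalar. Hence $P_1=e^uP$ and $P_2=\pm e^{-u}P$ for a constant $u$, and we finish as before.
\end{proof}

\section{Linearity on relative periods}\label{sec:rel}

We now replace $F$ by $\Phi$ and identify $H'$ with $H$. Thus $F$ is a conjugacy with
\[
\bar x'=\bar x,\qquad\bar y'=\bar y .
\]
If $R=0$ there is nothing left to prove. So assume $R\neq0$, which gives $d\geq3$, and assume that $M$ is arithmetic or $\dim R=1$. For $p\in\wM$ with imaginary part $y$, put
\[
\varphi_p(r)=b(y+r)-b(y).
\]
This is a homeomorphism between neighborhoods of $0$ in $R$ and in $R'$.

We first estimate $F$ on chambers. For $w\in\Tw$, let $|w|$ be the largest absolute value of its coefficients with respect to the $\alpha_i^*$. The letter $C$ denotes constants depending only on $M$ and $N$.

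\begin{lemma}\label{lem:slope}
For every point $(x,h)$ of every chamber, $F(x,h)$ is horizontally periodic. Its imaginary part is $Lh$, where $L:\Tw\to\Tw'$ is linear and $|Lw|\leq C|w|$.
\end{lemma}

\begin{proof}
The twists $\tau_n$ and $\rho(\tau_n)$ agree on $H$, and $\bar w_n\neq0$ when $n\in\Lambda_j$ is positive. So each $c_j'$ is proportional to $c_j$. In Proposition \ref{prop:chamber} we may take $\overline{\beta(x)}=\bar x$, and then normalize so that $c_j'=c_j$ for all $j$. With this choice $\overline{Lw}=\bar w$, and therefore $y'(x,h)=Lh$.

\emph{Step 1: $F(x,h)$ is horizontally periodic.} The set $\cU=\cX\times\{h\}$ is a component of a level set of $y$, since a saddle connection collapses at each boundary point of $\cX$. Its image in $M$ is closed. Indeed, along a sequence converging in $M$ the horizontal lengths are bounded above and below, and the twist parameters can be made bounded using the $\tau_n$.

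By Proposition \ref{prop:product}, $\cU'=F(\cU)$ is a component of a level set of the imaginary part on $\widetilde N$. Its image in $N$ is closed and horocycle invariant. By (C4) it contains a horizontally periodic surface. Hence $\cU'=\cX'\times\{Lh\}$ for some chamber of $N$.

\emph{Step 2: $L(\Tw)\subseteq\Tw'$.} For $n\in\Lambda_j$, the element $\rho(\tau_n)$ preserves $\cU'$, so it acts by a symmetry of the cylinder diagram. There is an integer $e\geq1$, depending only on the stratum of $N$, such that $\rho(\tau_n)^e$ fixes every horizontal saddle connection. This power acts on cohomology as a multitwist, so there are integers $n_i'$ with
\begin{equation}\label{eq:multi}
e\,c_j(v)\,Lw_n=\sum_in_i'\,\alpha_i'(v)\,\alpha_i'^*\qquad(v\in T').
\end{equation}
The $\alpha_i'^*$ are independent. Hence $L(\Tw_j)$ is supported on the class $\cC_j'$ of cylinders whose core functionals are proportional to $c_j$.

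\emph{Step 3: $L(\Tw^+)\subseteq\Tw'^+$.} Suppose not. Take a segment $h_s$ in $\Tw^+$ with $h_0=h$, such that a coefficient of $Lh_s$ first vanishes at $s=1$. For $s<1$ the point $F(x,h_s)$ stays in the chamber $\cX'\times\Tw'^+$. Let $\delta$ be a saddle connection crossing the collapsing cylinder once. At $s=1$ it is homologous to a chain of horizontal saddle connections. Step 2, applied at $(x,h_1)$, shows that $Lh$ vanishes on $\delta$. But $Lh(\delta)$ is the original height of the cylinder, a contradiction.

\emph{Step 4: the estimate.} Let $\ell$ and $\ell'$ be circumferences of cylinders in $\cC_j$ and $\cC_j'$. By (C3) there is $n\in\Lambda_j$ with all entries in $[1,C]$. Put $v=x'$ in \eqref{eq:multi} and pair with $x'$. This gives
\[
e\sum_in_i\,\alpha_i(x)^2=\sum_in_i'\,\alpha_i'(x')^2 .
\]
By Step 3 the integers $n_i'$ are nonnegative, and they are not all zero. With (C3) for $M$ and $N$ we get $\ell'\leq C\ell$. The same argument for $F^{-1}$ gives $\ell\leq C\ell'$.

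If $w\in\Tw_j$ has nonnegative coefficients, then so does $Lw$, and
\[
\ell'|Lw|\leq C\langle x',Lw\rangle=C\langle x,w\rangle\leq C\ell|w|.
\]
Thus $|Lw|\le C|w|$. The coefficients of $w_n$ are positive and comparable to each other. By adding a multiple of $w_n$, any $w\in\Tw_j$ can be written as a difference of two nonnegative vectors of size at most $C|w|$. The estimate follows.
\end{proof}

\begin{proposition}\label{prop:affine}
There are linear isomorphisms $S,S_0:R\to R'$ such that, on every box, $b(y+r)=b(y)+Sr$ and $a(x+r)=a(x)+S_0r$ for $r\in R$.
\end{proposition}

\begin{proof}
We first show that $\varphi_p$ is differentiable at $0$ for almost every $p$. If $\dim R=1$, the restriction of $b$ to each line $y+R$ in a box is monotone. The claim then follows from the theorems of Lebesgue and Fubini.

Suppose $M$ is arithmetic. Regard elements of $R$ and $R'$ as functions on the singular points modulo constants, and measure them by their oscillation. On a horizontally periodic surface, the coefficients of $r\in R\cap\Tw$ are the differences of its values across the cylinders. So $|r|$ is uniformly comparable to the oscillation of $r$.

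The $y$ with $\bar y$ rational are dense in any box. Fix one, with absolute periods in $\frac1q\ZZ$. All surfaces of the box with imaginary part in $y+R$ are horizontally periodic. Two singular points can be joined by a horizontal saddle connection only if the imaginary period between them lies in $\frac1q\ZZ$. Hence, outside a locally finite union of hyperplanes in $y+R$, all of $R$ vanishes on the horizontal saddle connections, that is, $R\subseteq\Tw$. By Lemma \ref{lem:slope}, the restriction of $b$ to $y+R$ is locally affine with slope at most $C$ away from these hyperplanes. Being continuous, it is $C$-Lipschitz. By density this holds for every $y$, and the theorems of Rademacher and Fubini give the claim.

Now choose a generic $p\in\wM_1$ at which $\varphi_p$ has a derivative $S$ at $0$. Given $q\in\wM_1$, choose $p_k=\gamma_kg_{-t_k}p\to q$ with $t_k\to\infty$. The deck groups act trivially on $R$ and $R'$, and $F$ commutes with the flow. So for small $r$,
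\[
\varphi_q(r)=\lim_k\varphi_{p_k}(r)=\lim_ke^{t_k}\varphi_p(e^{-t_k}r)=Sr .
\]
The map $S$ is invertible because $\varphi_q$ is a local homeomorphism. Applying this to $J^{-1}FJ$ gives $S_0$.
\end{proof}

At this point $F$ could still translate the relative periods by an arbitrary continuous function of the absolute periods. Collisions of zeros rule this out.

\begin{proposition}\label{prop:linear}
There are linear isomorphisms $P_1,P_2:T\to T'$ with $x'=P_1x$ and $y'=P_2y$ on $\wM$.
\end{proposition}

\begin{proof}
By Proposition \ref{prop:affine}, $F$ matches the paths $(x+sr,y)$ with the paths $(x'+sS_0r,y')$. So by (C5), if $p$ has a horizontal saddle connection on which $R$ does not vanish, then $F(p)$ has one on which $R'$ does not vanish.

Let $m$ be a saddle connection on some surface, regarded as a functional on $T$, with $m|_R\neq0$. Rotate it to be horizontal and take a small box in which it persists. For each $y$ in the box with $m(y)=0$, there is an integral class $m'$ with $m'|_{R'}\neq0$ and $m'(b(y))=0$. By Baire's theorem, one class $m'$ works on a nonempty open subset of the hyperplane $\ker m$. Choose $r\in R$ with $m(r)=1$. For $y$ near a point of that subset,
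\[
m'(b(y))=m'\big(b(y-m(y)r)\big)+m(y)\,m'(Sr)=m'(Sr)\,m(y).
\]
Since $b$ is open, $m'(Sr)\neq0$. So $m(y)$ is a linear function of $y'$ on a nonempty open subset of $\wM$.

Let $O_m$ be the set of all points near which $m(y)$ is a linear function of $y'$. It is open and $A$-invariant. It is also $\Gamma$-invariant, because $m\circ\gamma-m$ factors through $H$ and $\bar y=\bar y'$. By Lemma \ref{lem:hopf} it is dense.

Finitely many such $m$ span $R^*$, for instance the suitable edges of one triangulation. On the intersection of the corresponding sets $O_m$, the map $b$ is locally linear. This intersection is dense and connected by Lemma \ref{lem:hopf}. So $y'=P_2y$ there for a single linear map $P_2$, and hence everywhere. The argument for $x$ is the same.
\end{proof}

\begin{proof}[Finishing the proof of Theorems \ref{thm:main} and \ref{thm:conj}]
By Propositions \ref{prop:abs}, \ref{prop:absconj} and \ref{prop:linear}, it remains to show that $E=P_2^{-1}P_1$ is the identity. It commutes with $\Gamma$ and induces the identity on $H$. Commuting with $\tau_n$ for $n\in\Lambda_j$ gives
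\[
c_j(v)Ew_n=c_j(Ev)w_n=c_j(v)w_n .
\]
So $E$ fixes the space $\Tw$ of every chamber pointwise. The span of these spaces is $\Gamma$-invariant. It surjects onto the irreducible module $H$, and it contains $R$ by (C2). It is therefore all of $T$, and $E$ is the identity.
\end{proof}

We end with the application to totally geodesic subvarieties. As in \cite{BS}, the last step is the following theorem of Gekhtman and Greenfield \cite[Thm.~1.3]{GG}, based on \cite{Ma}. If $X\in\mathcal M_{g,n}$ with $2g+n\geq5$, then every complex linear isometric embedding $Q(X)\to Q(Y)$ is a scalar multiple of pullback by a holomorphic map $Y\to X$.

\begin{proof}[Proof of Corollary \ref{cor:cover}]
Let $M$ and $N$ be the linear manifolds associated to $\mathcal M_{g,n}$ and $Z$. Then $M$ has rank $3g-3+n\geq2$ and rel zero. The conclusion is unaffected by passing to mirror images, so by Theorem \ref{thm:main} we may assume there is a linear isomorphism $\Phi:M\to N$.

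The local systems $H$ and $H'$ carry polarized variations of Hodge structure of weight one \cite{Fi2}. By Zariski density, the isomorphism $H\to\Phi^*H'$ spans the space of flat homomorphisms between them. By the theorem of the fixed part \cite{Sc} it has type $(0,0)$, so it preserves $H^{1,0}$.

On both sides, $H^{1,0}$ is the tangent space to the fibers of $(Y,q)\mapsto Y$. Indeed, along such a fiber the orders of the singularities are locally constant. Hence $\dot q/q$ has at most simple poles, located at zeros of $q$, and the variation $\dot q/2\sqrt q$ of $\sqrt q$ is holomorphic. This gives one inclusion, and both spaces have half the total dimension.

Therefore $\Phi$ descends locally to a biholomorphism $f$ from an open subset of Teichm\"uller space to an open subset of a lift $\widetilde Z$ of $Z$. Let $Y=f(X)$, and rescale $\Phi$ by a constant so that it preserves the area norm of quadratic differentials. Since $\Phi$ commutes with the flow, $df$ preserves the Teichm\"uller norm on an open cone of tangent vectors at $X$. That norm is $C^1$, and at the tangent vector of the geodesic of a unit differential $q$ its derivative is the real part of the pairing with $q$. Differentiating gives
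\[
df^*\Phi(q)=q
\]
for $q$ in an open cone of $Q(X)$.

By \cite[Prop.~3.1, Cor.~3.2]{BS}, $Q_Y\widetilde Z$ is a linear subspace of $Q(Y)$ which maps isomorphically to $T_Y^*\widetilde Z$. So on this cone $\Phi$ agrees with a complex linear isomorphism $I:Q(X)\to Q_Y\widetilde Z$. The functions $\|q\|$ and $\|Iq\|$ agree on an open set. They are real analytic outside a proper complex subvariety, so they agree everywhere. The theorem of Gekhtman and Greenfield now gives $\pi:Y\to X$ with $Q_Y\widetilde Z=\pi^*Q(X)$.
\end{proof}

\end{document}
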